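\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\X}{\mathbf{X}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SA}{SA}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\spn}{span}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The Sherali-Adams Hierarchy for Graph Colouring\\ with Polynomially Many Colours}
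\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Ciardo and \v{Z}ivn\'y proved that no constant level of the Sherali-Adams hierarchy distinguishes $3$-colourable graphs from graphs of large constant chromatic number. We extend this to polynomially many colours: The $k$-th level accepts $n$-vertex graphs of chromatic number $n^{\Omega(1/\log k)}$. The level may grow with $n$, the graphs have no large independent set, and the $3$-clique may be replaced by any non-bipartite graph.

It is natural to expect more, namely that $n^{\Omega(1)}$ levels are needed for $n^{\Omega(1)}$ colours, as is the case for local consistency. We disprove this. For all $c$ and $\eps>0$, every sufficiently large $n$-vertex graph that level $n^\eps$ accepts as $c$-colourable has chromatic number at most $n^\eps$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

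How many colours can a graph need when a linear program finds no obstacle to using three? The \emph{approximate graph colouring} problem asks to distinguish $c$-colourable graphs from graphs that are not $d$-colourable, where $3\le c\le d$. It is a central example of a promise constraint satisfaction problem, and it has recently been proved NP-hard for all constants $c$ and $d$~\cite{FMW,OAI}. Algorithms work in a very different range. For $c=3$, recent polynomial-time algorithms use $O(n^{0.19539})$ and $O(n^{4/23})$ colours on $n$-vertex graphs~\cite{BHL,Anand}. The main question now concerns numbers of colours that grow with $n$.

One way to approach this range is through unconditional results on hierarchies of relaxations. Ciardo and \v{Z}ivn\'y~\cite{CZ} proved that, for constant $c$ and $d$, no constant level of the Sherali-Adams hierarchy~\cite{SA} solves the problem. Their fooling instances are iterated line digraphs of cliques, whose chromatic number is an iterated logarithm of their size.

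\paragraph{Contributions}
We study the trade-off between the level and the number of colours, from both sides.

\medskip\noindent\textbf{(1) Polynomially many colours}
We show that the $k$-th level of the hierarchy for $3$-colouring accepts graphs that have only $d^{O(\log k)}$ vertices and are not $d$-colourable (Theorem~\ref{thm:lower}). Hence every constant level fails for some polynomial number of colours, and the theorem of~\cite{CZ} holds for every $d=n^{o(1)}$. The result is uniform in $k$ and $d$. For example, $n^{\Omega(1/\log\log n)}$ levels are needed for polylogarithmically many colours. It also holds when $3$-colourability is replaced by the promise of a homomorphism to any fixed non-bipartite graph.

\medskip\noindent\textbf{(2) No polynomial trade-off}
For the local consistency algorithm, the level needed for $3$ vs.\ $O(n^\eps)$ colouring lies between roughly $n^{1-3\eps}$ and $n^{1-2\eps}$~\cite{AD}. The ideal strengthening of (1) would be a lower bound of the same form $n/d^{O(1)}$ for Sherali-Adams. We show that no such bound holds: For every $c$ and $\eps>0$, $n^{o(1)}$ levels solve $c$ vs.\ $n^\eps$ colouring (Theorem~\ref{thm:upper}). In particular, this decision problem can be solved in time $2^{n^{o(1)}}$.

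\paragraph{Organisation}
Section~\ref{sec:prelims} fixes the notation, and Section~\ref{sec:overview} states the results and explains the ideas. The lower bound is proved in Section~\ref{sec:lower}. Section~\ref{sec:glue} proves a combinatorial result on colourings, from which the upper bound is derived in Section~\ref{sec:upper}. Section~\ref{sec:gap} describes the gap that remains.

\paragraph{Related work}
The result of~\cite{CZ} was extended to constant levels of Sherali-Adams combined with affine integer programming~\cite{CZ2}, and an analogue for semidefinite programming combined with linear equations covers all non-bipartite graphs~\cite{CZ3}. Chan, Ng, and Peng~\cite{CNP} obtained linear level lower bounds, for a hierarchy stronger than Sherali-Adams, when $c\geq4$ and $d<\binom{c}{\lfloor c/2\rfloor}$. These results and the hardness results of~\cite{FMW,OAI} concern constant or very slowly growing $d$. Conneryd, Ghannane, and Pang~\cite{CGP} proved that cohomological consistency accepts random $D$-regular graphs up to level $n\cdot D^{-O(D)}$, which is informative for sublogarithmic $D$. Lower bounds with polynomially many colours are known for local consistency~\cite{AD}, which is weaker than Sherali-Adams, and for vector colouring~\cite{FLS}. We know of no earlier such bound for all constant levels of Sherali-Adams.

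Our instances are sparse random graphs, as in~\cite{Erdos,AD}. The use of such graphs, of closures, and of correlation decay along long paths against Sherali-Adams goes back to work on Max-Cut~\cite{FK,CMM}. The new difficulty here is to combine exact consistency with perfect completeness. On the algorithmic side, O'Donnell and Schramm~\cite{OS} and Hopkins, Schramm, and Trevisan~\cite{HST} showed that Sherali-Adams can imitate spectral arguments. We use their idea together with conditioning~\cite{BRS} (applied to colouring in~\cite{AG}) and decompositions into small non-expanding sets~\cite{ABS,Steurer}. These methods take care of a constant fraction of the edges. The result of Section~\ref{sec:glue} lets us take care of all of them.

\section{Preliminaries}
\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$, and $\log$ is the logarithm to base $2$.

\paragraph{Graphs}
Graphs are finite, simple, and undirected. We write $\X[S]$ for an induced subgraph, $\chi(\X)$ for the chromatic number, and $\K_c$ for the $c$-clique. For odd $g\ge3$, the cycle $\CC_g$ has vertex set $\Z_g$, with $x$ adjacent to $x\pm1$. The length of a path or cycle is its number of edges.

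\paragraph{Sherali-Adams LP hierarchy}
For $k\ge2$, we say that $\SA^k(\X,\HH)$ \emph{accepts} if there are probability distributions $\mu_S$ on the homomorphisms $\X[S]\to\HH$, one for each $S\subseteq V(\X)$ with $|S|\le k$, such that $\mu_S$ is the marginal of $\mu_{S'}$ whenever $S\subseteq S'$. For graphs, this is equivalent to the definition in~\cite{CZ}. For fixed $\HH$, it is a linear program of size $|V(\X)|^{O(k)}$. Acceptance is preserved when $\HH$ is replaced by a graph to which it has a homomorphism.

\paragraph{Symmetry breaking}
We use the following classical result from distributed computing.

\begin{thm}[\cite{CV,Linial}]\label{thm:linial}
Fix $\Delta$. For every $Q\ge2$ there is a rule that selects a maximal independent set in every graph of maximum degree at most $\Delta$ whose vertices have distinct labels in $[Q]$, in such a way that the decision at a vertex depends only on the isomorphism type of the labelled ball of radius $O(\log^*Q)$ rooted at it.
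\end{thm}

\section{Overview of Results and Techniques}
\label{sec:overview}

Our first main result is the lower bound.

\begin{thm}\label{thm:lower}
For every non-bipartite graph $\HH$ there is a constant $C$ with the following property. For all integers $k,d\ge2$ and $n\ge d^{C\log k}$, there is an $n$-vertex graph $\X$ such that $\SA^k(\X,\HH)$ accepts and every independent set of $\X$ has fewer than $n/d$ vertices. In particular, $\chi(\X)>d$.
\end{thm}

It follows from a deterministic sufficient condition for acceptance.

\begin{defn}
A graph is \emph{$(t,Q)$-sparse} if it has no cycle of length at most $6t$, and every subgraph with $v\le Q$ vertices has at most $(1+\frac1{18t})v$ edges.
\end{defn}

\begin{prop}\label{prop:sparse}
For every odd $g\ge3$ there is $C_0\geq 1$ such that, for all $k\ge2$ and $t=\lceil C_0\log k\rceil$, $\SA^k(\X,\CC_g)$ accepts for every $(t,48tk)$-sparse graph $\X$.
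\end{prop}

The important feature is that $t$ depends neither on the size nor on the degrees of $\X$. To prove the proposition, one would like to give each small subgraph the uniform distribution on its homomorphisms to $\CC_g$. These distributions are only approximately consistent, because the colours at the ends of a long path are only approximately independent. We multiply them by a correction factor that makes the independence exact. A multiplicative correction cannot create an improper colouring, so we only have to keep the factor positive. The factor is an inclusion--exclusion sum over sets of paths of length $t$. To define it we break the symmetry along paths using distinct labels. The labels come from a random injection, which is the Sherali-Adams solution for cliques used in~\cite{CZ}.

Our second main result shows that the level and the number of colours cannot both be polynomial.

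\begin{thm}\label{thm:upper}
For every $c\geq 2$ and $\eps>0$ there is $n_0$ with the following property. If $\X$ has $n\ge n_0$ vertices and $\SA^k(\X,\K_c)$ accepts for some $k\ge n^\eps$, then $\chi(\X)\le n^\eps$.
\end{thm}

The proof follows one colour class, and it is by downward induction on the probability that a vertex belongs to the class. A set of vertices is easy to colour if conditioning on a few other vertices changes their probabilities noticeably. We find a random partition into easy sets that keeps each edge inside a part with constant probability. Then $O(\log n)$ samples of the partition cover all edges. However, the product of $O(\log n)$ colourings uses far too many colours. The next result reduces the number of factors to a constant, at a price of $n^\eps$.

\begin{prop}\label{prop:glue}
For all $p,\eps\in(0,1)$ there is an integer $M\geq1$ such that the following holds for all large $n$ and all $d\ge1$. Let $\X$ have at most $n$ vertices. Suppose that there is a random partition of $V(\X)$ such that every part induces a graph of chromatic number at most $d$, and each edge lies inside a part with probability at least $p$. Then $\chi(\X)\le n^\eps d^M$.
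\end{prop}

The reason is that a vertex carries only $\log n$ bits of information, so the parts containing it in the different samples nearly determine one another. Each vertex $u$ can therefore choose boundedly many of its parts so that every neighbour can guess one of them from a short list. Random selection then separates $u$ from the neighbours that lie in none of the chosen parts.

\section{Sherali-Adams acceptance of sparse graphs}
\label{sec:lower}

In this section, we prove Proposition~\ref{prop:sparse} and Theorem~\ref{thm:lower}. Fix an odd $g\ge3$, and put $\omega=e^{2\pi\mathrm i/g}$ and $\rho=\cos(\pi/g)$. For uniformly random $s\in\{\pm1\}^\ell$, let $\Sigma s\in\Z_g$ be the sum of its entries and let $q_\ell(z)=\Pr[\Sigma s=z]$. For nonzero $j\in\Z_g$, the number $\E\,\omega^{j\Sigma s}=\cos^\ell(2\pi j/g)$ has modulus at most $\rho^\ell$. Hence $|gq_\ell(z)-1|\le g\rho^\ell$. Fix an integer $b\ge2$ such that $2g\rho^\ell\le\rho^{\ell/2}$ for all $\ell\ge b$.

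Call a function $\varphi:\{\pm1\}^\ell\to\R$ \emph{transparent} if
\[
\E\big[\varphi(s)\,\omega^{j\Sigma s}\big]=\cos^\ell(2\pi j/g)\qquad\text{for all nonzero }j\in\Z_g .
\]
Thus a transparent function behaves like the constant $1$ at all nonzero frequencies.

\begin{lem}\label{lem:transparent}
\begin{enumerate}
\item[(i)] For $\ell\ge b$, the function $\beta_\ell(s)=1-1/(gq_\ell(\Sigma s))$ is transparent, has mean zero, and satisfies $|\beta_\ell|\le\rho^{\ell/2}$.
\item[(ii)] There is a transparent function on $\{\pm1\}^{b+1}$ of the form $\psi(s_0,\dots,s_b)=s_0\,h(s_1+\dots+s_b)$, where $h:\Z_g\to\R$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\E[\omega^{j\Sigma s}/(gq_\ell(\Sigma s))]=\frac1g\sum_z\omega^{jz}$, which is $1$ for $j=0$ and $0$ otherwise. Also $g\rho^\ell\le\frac12$, so $|\beta_\ell|\le2g\rho^\ell\le\rho^{\ell/2}$.

(ii) For $j\neq0$ we have $\E[s_0\omega^{js_0}]=\mathrm i\sin(2\pi j/g)$, which is nonzero because $g$ is odd. So we need
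\[
\sum_z q_b(z)h(z)\,\omega^{jz}=\frac{\cos^{b+1}(2\pi j/g)}{\mathrm i\sin(2\pi j/g)}\qquad(j\ne0).
\]
Require the sum to be $0$ for $j=0$. Replacing $j$ by $-j$ conjugates the right-hand side, and $q_b>0$. Hence Fourier inversion gives a real solution $h$.
\end{proof}

Put $\Lambda=\max(1,\|\psi\|_\infty)$, which depends only on $g$. Next, we cut labelled paths into short segments by a local rule.

\begin{lem}\label{lem:marks}
For every $Q\ge2$ there are an integer $R>b$ with $R=O(\log^*Q)$ and a set $\mathcal M\subseteq[Q]^{2R+1}$, closed under reversal, with the following property. In a path with distinct labels in $[Q]$, call a vertex \emph{deep} if it is the centre of a subpath of length $2R$, and \emph{marked} if moreover the label sequence of that subpath is in $\mathcal M$. Then distinct marked vertices are at distance at least $b$, and any $2b$ consecutive deep vertices include a marked one.
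\end{lem}

\begin{proof}
Join the vertices of the path that are at distance less than $b$, and apply Theorem~\ref{thm:linial} to the resulting graph. For a suitable $R$, the decision at a deep vertex depends only on the label sequence around it, up to reversal. Let $\mathcal M$ consist of the sequences for which the vertex is selected. The two properties follow from independence and maximality.
\end{proof}

Both properties involve only subpaths of length at most $2R+2b$. They therefore also hold in cycles of greater length.

\paragraph{Parameters}
Let $k\geq2$, $t=\lceil C_0\log k\rceil$, and $Q=48tk$, and take $R$ from Lemma~\ref{lem:marks}. As $C_0\to\infty$, we have $t\to\infty$ and $(\log Q)/t\to0$, hence $R/t\to0$, all uniformly in $k$. We can thus fix $C_0\geq1$, depending only on $g$, such that
\begin{equation}\label{eq:params}
t\ge2R+4b,\qquad \Lambda^2\rho^{t/4-R-2b}\le1,\qquad Q^{3/t}\le\rho^{-1/8},\qquad t^2\sum_{\ell\ge t}\rho^{\ell/8}\le\frac12 .
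\end{equation}
Let $\X$ be $(t,Q)$-sparse. A subgraph of $\X$, not necessarily induced, is \emph{small} if it has at most $Q$ vertices.

\paragraph{The correction factor}
Let $F$ be a small subgraph whose vertices have distinct labels in $[Q]$. A \emph{signing} $s$ of $F$ assigns a value $s(u,v)=-s(v,u)\in\{\pm1\}$ to each ordered pair of adjacent vertices.

Let $\mathcal J(F)$ be the family of all sets $J$ of paths of length $t$ in $F$ whose union $\bigcup J$ has maximum degree at most $2$. Every component of such a union $A$ is a path of length at least $t$ or a cycle of length more than $6t$. Mark vertices in each component as in Lemma~\ref{lem:marks}. We define two kinds of \emph{pieces} of $A$, each with a \emph{factor} that depends on the signs along it.
\begin{itemize}
\item A \emph{block} is a subpath between two consecutive marked vertices. Its length $\ell$ is between $b$ and $2b$, and its factor is $\beta_\ell$. The direction of traversal does not matter, as $q_\ell(z)=q_\ell(-z)$.
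\item A \emph{cap} is a subpath of length $b+1$ that starts at a vertex of degree one in $A$. Its factor is $\psi$, with the signs read starting from that vertex.
\end{itemize}
The pieces are edge-disjoint, since $R>b$. Let $\varphi_A(s)$ be the product of their factors, with $\varphi_\emptyset=1$, and set
\[
D_F(s)=\sum_{J\in\mathcal J(F)}(-1)^{|J|}\,\varphi_{\bigcup J}(s).
\]
The cancellation between overlapping paths in the next proof is the one familiar from the Goulden--Jackson cluster method~\cite{GJ}.

\begin{lem}\label{lem:positive}
$D_F(s)>0$ for every signing $s$.
\end{lem}

\begin{proof}
Write $D_F=\sum_A a(A)\varphi_A$, where $a(A)$ is the sum of $(-1)^{|J|}$ over all $J$ with union $A$. Both $a(A)$ and $\varphi_A$ are products over the components of $A$. Let $P$ be a path or cycle of length $\ell\ge t$ in $F$.

If $P$ is a path, a set $J$ with union $P$ corresponds to an increasing sequence of starting positions from $0$ to $\ell-t$ with gaps at most $t$. So $-a(P)$ is the coefficient of $y^{\ell-t}$ in
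\[
\frac1{1+y+\dots+y^t}=\frac{1-y}{1-y^{t+1}},
\]
and $|a(P)|\le1$. If $P$ is a cycle, number its positions $0,\dots,\ell-1$. There are at most $t^2$ choices for the smallest and largest starting positions, and the same computation applies to each. So $|a(P)|\le t^2$ in both cases.

All but at most $2R+4b$ edges of $P$ lie in blocks. By Lemma~\ref{lem:transparent} and~\eqref{eq:params},
\[
|\varphi_P|\le\Lambda^2\rho^{(\ell-2R-4b)/2}\le\rho^{\ell/4}.
\]
Two vertices of $F$ are joined by at most one path of length at most $t$. Hence $P$ is determined by a sequence of $\lceil\ell/t\rceil+1\le3\ell/t$ vertices, and there are at most $Q^{3\ell/t}\le\rho^{-\ell/8}$ choices of $P$ of length $\ell$. By~\eqref{eq:params}, $\sum_P|a(P)\varphi_P|\le\frac12$. Therefore
\[
|D_F-1|\le\prod_P\big(1+|a(P)\varphi_P|\big)-1\le e^{1/2}-1<1.\qedhere
\]
\end{proof}

A homomorphism $x:F\to\CC_g$ defines the signing $\partial x(u,v)=x(v)-x(u)$. Put
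\[
w_F(x)=g^{-|V(F)|}\,(g/2)^{|E(F)|}\,D_F(\partial x),
\]
and put $w_F(x)=0$ for maps $x:V(F)\to\Z_g$ that are not homomorphisms.

A \emph{thread} in $F$ is a path of length $3t$ whose interior vertices have degree $2$ in $F$. A \emph{deletion} removes either a vertex of degree at most one or all interior vertices of a thread.

\begin{lem}\label{lem:delete}
If $F'$ is obtained from $F$ by a deletion and inherits its labels, then $w_{F'}$ is the marginal of $w_F$ on $V(F')$.
\end{lem}

\begin{proof}
It suffices to fix a homomorphism $x:F'\to\CC_g$ and sum $w_F$ over its extensions. If the deleted vertex is isolated, there are $g$ extensions and $D_F=D_{F'}$, so the claim holds.

Suppose that a vertex $v$ of degree one is deleted. The two extensions correspond to the two signs of the edge at $v$. Since $g^{-1}\cdot(g/2)\cdot2=1$, we must show that the average of $D_F$ over this sign is $D_{F'}$. If $\bigcup J$ contains the edge, it has a cap starting at $v$, and the term of $J$ averages to zero by the form of $\psi$. The other terms make up $D_{F'}$.

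Suppose finally that the interior of a thread $W=v_0v_1\dots v_{3t}$ is deleted. Let $s\in\{\pm1\}^{3t}$ be the signs along $W$, and keep the signs $\partial x$ elsewhere. The extensions of $x$ correspond to the vectors $s$ with $\Sigma s=z$, where $z=x(v_{3t})-x(v_0)$. Since $g^{-(3t-1)}(g/2)^{3t}2^{3t}=g$, we must show that
\[
g\,\E_s\big[\one_{\Sigma s=z}\,D_F\big]=\sum_{j\in\Z_g}\omega^{-jz}\,\E_s\big[\omega^{j\Sigma s}D_F\big]
\]
equals $D_{F'}(\partial x)$.

\emph{The term $j=0$ equals $D_{F'}(\partial x)$.} Let $A=\bigcup J$. If $A$ contains all of $W$, then by~\eqref{eq:params} it has a block inside $W$. The factor of this block has mean zero, and no other factor uses its edges. If $A$ contains some but not all edges of $W$, then an interior vertex of $W$ has degree one in $A$, and $\varphi_A$ averages to zero over the sign of its edge. The remaining sets $J$ are exactly those in $\mathcal J(F')$.

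\emph{The terms $j\ne0$ vanish.} Let $P=v_t\dots v_{2t}$. Its vertices have degree $2$ in $F$, so adding or removing $P$ is an involution on $\mathcal J(F)$. Take $J\in\mathcal J(F)$ with $P\notin J$, and let $A=\bigcup J$ and $A'=A\cup P$. It suffices to prove
\begin{equation}\label{eq:toggle}
\E_s\big[\omega^{j\Sigma s}\varphi_A\big]=\E_s\big[\omega^{j\Sigma s}\varphi_{A'}\big].
\end{equation}
Whether a path of $F$ is a piece of $A$, and with which factor, depends only on the part of $A$ within distance $R$ of that path. A piece has length at most $2b$. So a piece of $A$ or $A'$ that is not contained in $W$ is at distance at least $t-2b>R$ from $P$. Consequently $A$ and $A'$ have the same pieces not contained in $W$. Let $W_0$ be the set of edges of $W$ not used by these pieces, and fix all signs outside $W_0$. The other pieces of $A$ are edge-disjoint and lie in $W_0$, and their factors are transparent. (For a cap read against the direction of $W$, use transparency at $-j$.) Thus the average over the signs on $W_0$ contributes the factor $\cos^{|W_0|}(2\pi j/g)$. The same holds for $A'$, which proves~\eqref{eq:toggle}.
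\end{proof}

Let $\bar w_F$ be the average of $w_F$ over all injective labellings $V(F)\to[Q]$. The restriction of a uniformly random injection is uniformly random, so Lemma~\ref{lem:delete} also holds for $\bar w$.

\paragraph{Closures}
Let $S\subseteq V(\X)$ with $|S|\le k$. A small subgraph $F$ with $S\subseteq V(F)$ is \emph{$S$-reduced} if every deletion applicable to it would remove a vertex of $S$.

\begin{lem}\label{lem:closure}
There is an $S$-reduced subgraph $\cl(S)$ that contains all the others. It contains $\X[S]$, and $\cl(\emptyset)$ is empty. If $S\subseteq S'$ and $|S'|\le k$, then $\cl(S)$ is obtained from $\cl(S')$ by a sequence of deletions.
\end{lem}

\begin{proof}
Let $F$ be $S$-reduced, with $v$ vertices and $e$ edges. We first show that $v\le24t|S|$. Let $B$ consist of $S$ and the vertices of degree at least $3$. All other vertices have degree $2$. A cycle meeting $B$ at most once would contain a thread whose interior avoids $S$. So the edges of $F$ split into paths with ends in $B$ and interiors outside $B$, each of length less than $3t$. Their number is $m=e-v+|B|$. Counting degrees gives $2m\ge3(|B|-|S|)$, whence $m\le3(e-v)+3|S|$. By sparsity,
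\[
v\le e+|S|\le 9t(e-v)+(9t+1)|S|\le v/2+(9t+1)|S|.
\]
So $v\le24t|S|\le Q/2$.

Next, if a small subgraph $F^*$ contains $F$, then a deletion in $F^*$ that avoids $S$ removes no vertex of $F$. Indeed, vertices of $F$ outside $S$ have degree at least $2$ in $F$. So if the interior of a thread of $F^*$ avoids $S$ and meets $F$, then the whole thread is a thread of $F$, which is impossible.

It follows that the union of two $S$-reduced subgraphs is small and $S$-reduced. As $\X[S]$ is $S$-reduced, $\cl(S)$ exists and contains it. The size bound shows that $\cl(\emptyset)$ is empty.

Adding the missing vertices of $S'$ to $\cl(S)$, as isolated vertices, gives an $S'$-reduced subgraph. So $\cl(S)\subseteq\cl(S')$. Apply deletions avoiding $S$ to $\cl(S')$ for as long as possible. The result is $S$-reduced and contains $\cl(S)$, so it equals $\cl(S)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
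Let $\mu_S$ be the marginal of $\bar w_{\cl(S)}$ on $S$. It is nonnegative by Lemma~\ref{lem:positive}, and it is supported on homomorphisms because $\X[S]\subseteq\cl(S)$. By Lemmas~\ref{lem:delete} and~\ref{lem:closure}, $\mu_S$ is the marginal of $\mu_{S'}$ whenever $S\subseteq S'$. Taking $S=\emptyset$ shows that every $\mu_{S'}$ has total mass $1$.
\end{proof}

It remains to find sparse graphs without large independent sets, by the classical argument of Erd\H{o}s~\cite{Erdos}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $\HH$ contains an odd cycle, we may assume that $\HH=\CC_g$. Take $t$ and $Q$ as above, and put $\gamma=1/(18t)$ and $D=n^{\gamma/8}$. As $t\le2C_0\log k$, we have $D\ge d^{C/(288C_0)}$. By taking $C$ large, we ensure that $D\ge d^2$ and that $D$ exceeds any given absolute constant. Also $Q\le48t\,2^t\le D^{72t}=\sqrt n$.

Consider the random graph $G(n,D/n)$. The expected number of subgraphs with $v\le Q$ vertices and $\lfloor(1+\gamma)v\rfloor+1$ edges is at most
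\[
\Big(\frac{en}v\Big)^v\Big(\frac{2vD}n\Big)^{(1+\gamma)v}\le\big(4eD^2n^{-\gamma/2}\big)^v=(4e/D^2)^v .
\]
The expected number of cycles of length at most $6t$ is at most $2D^{6t}=2n^{1/24}$. The expected number of independent sets of size $a=\lceil n/(4\sqrt D)\rceil$ is at most $(4e\sqrt D\,e^{-\sqrt D/16})^a$. For large $D$, some outcome therefore has no such subgraph for any $1\le v\le Q$, at most $\sqrt n$ such cycles, and no such independent set.

Remove an edge from each short cycle. The resulting graph $\X$ is $(t,Q)$-sparse, and its independent sets have size less than $a+\sqrt n<n/\sqrt D\le n/d$. Proposition~\ref{prop:sparse} completes the proof.
\end{proof}

\section{Gluing colourings along random partitions}
\label{sec:glue}

In this section, we prove Proposition~\ref{prop:glue}. The notation of Section~\ref{sec:lower} is no longer in use.

A \emph{ranked set} is a nonempty finite set $\Theta$, with its uniform probability measure $\mu$, together with a function $r:2^\Theta\to[0,1]$ that is nondecreasing under inclusion. For $f:\Theta\to[0,\infty)$, a \emph{Poisson sample of intensity $f$} is a multiset in which the multiplicities of the points $\theta$ are independent Poisson variables of means $f(\theta)\mu(\theta)$. We apply $r$ to a multiset through its underlying set. The expected value of $r$ on such a sample is
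\begin{equation}\label{eq:Phi}
\Phi(f)=e^{-\int f\,d\mu}\sum_{i\ge0}\frac1{i!}\int r(\{\theta_1,\dots,\theta_i\})\,f(\theta_1)\cdots f(\theta_i)\,d\mu^i .
\end{equation}
The functional $\Phi$ is nondecreasing in $f$. We first find one sample size at which the rank has nearly stopped growing on a large part of every dense set.

\begin{lem}\label{lem:saturate}
For all $p,\gamma,\delta\in(0,1)$ and $m_0\in\mathbb N$, there is $m_1$ with the following property. For every ranked set there is an integer $m\in[m_0,m_1]$ such that every $S\subseteq\Theta$ with $\mu(S)\ge p$ has a subset $S'$ with
\[
\mu(S')\ge p/2\qquad\text{and}\qquad\Phi(m\one_{S'})-\Phi(\gamma m\one_{S'})\le\delta .
\]
\end{lem}

\begin{proof}
Suppose not. Then for each $N$ there is a ranked set $(\Theta_N,\mu_N,r_N)$ with sets $S_{N,m}$, for $m_0\le m\le N$, such that $S_{N,m}$ violates the conclusion for $m$. Put $S_{N,m}=\emptyset$ for $m>N$. Map $\Theta_N$ to the compact space $\Omega=\{0,1\}^{\{m_0,m_0+1,\dots\}}$ by recording membership in these sets.

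Pass to a subsequence along which the images of $\mu_N$ converge weakly to a probability measure $\mu$ and, for each $i\geq0$, the images of the measures $r_N(\{\theta_1,\dots,\theta_i\})\,d\mu_N^i$ converge weakly on $\Omega^i$. The $i$-th limit is at most $\mu^i$, so it has a density $r^{(i)}:\Omega^i\to[0,1]$. For bounded measurable $f\ge0$ on $\Omega$, define $\Phi(f)$ by~\eqref{eq:Phi} with $r^{(i)}$ in place of $r$. If $f$ depends on finitely many coordinates, then $\Phi(f)$ is the limit of the corresponding values on $\Theta_N$.

If uniformly bounded nonnegative functions $f_j$ converge weak-$*$ to $f$ in $L^\infty(\mu)$, then $\Phi(f_j)\to\Phi(f)$. Indeed, each $r^{(i)}$ can be approximated in $L^1(\mu^i)$ by finite sums of product functions, so each term of the series converges, and the series is dominated. In particular, $\Phi$ is continuous along uniformly bounded sequences that converge in $L^1$. Approximation by functions and sets that depend on finitely many coordinates now gives two facts. First, $\Phi$ is nondecreasing. Second, the set $S_m\subseteq\Omega$ on which coordinate $m$ equals $1$ has measure at least $p$, and
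\begin{equation}\label{eq:growth}
\Phi(m\one_{S'})-\Phi(\gamma m\one_{S'})\ge\delta\qquad\text{for all measurable }S'\subseteq S_m\text{ with }\mu(S')>p/2 .
\end{equation}

Let $m\to\infty$ along a subsequence on which $\one_{S_m}$ converges weak-$*$ to some $f$. Put $U=\{f\ge p/4\}$, $S'_m=S_m\cap U$, and $L=\sup_{a>0}\Phi(a\one_U)\le1$. Then $\mu(S'_m)\to\int_Uf\,d\mu\ge3p/4$, and $\Phi(m\one_{S'_m})\le L$. On the other hand, for every fixed $a>0$,
\[
\liminf_m\Phi(\gamma m\one_{S'_m})\ \ge\ \lim_m\Phi(a\one_{S'_m})\ =\ \Phi(af\one_U)\ \ge\ \Phi\big(\tfrac{ap}4\one_U\big).
\]
Letting $a\to\infty$ shows that the left-hand side is at least $L$. This contradicts~\eqref{eq:growth}.
\end{proof}

The proof of the next lemma uses double sampling, as in the theory of $\eps$-nets~\cite{HW}.

\begin{lem}\label{lem:anchors}
For all $p,\eps\in(0,1)$ there is an integer $M$ with the following property. Every ranked set has a subset $I$ with $1\le|I|\le M$ such that, for every $S\subseteq\Theta$ with $\mu(S)\ge p$, there are $B\subseteq S$ with $|B|\le M$ and $\theta\in I$ satisfying
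\[
r(B\cup\{\theta\})-r(B)\le\eps/|I| .
\]
\end{lem}

\begin{proof}
Choose $\gamma\in(0,\frac12)$ with $(4e/(3\gamma))^{3\gamma}\le2^{p/8}$, put $\delta=\gamma\eps/8$, and let $m_0$ be large in terms of $p$ and $\gamma$. Take $m_1$ and $m$ from Lemma~\ref{lem:saturate}. Put $M=2m_1$, $\tau=\eps/(2m)$, and
\[
\spn(B)=\{\theta:r(B\cup\{\theta\})-r(B)\le\tau\}.
\]
Let $X$ and $Y$ be independent Poisson samples of constant intensity $m$. We count their members with multiplicity. Say that $X$ \emph{fails} if there is $S$ with $\mu(S)\ge p$ such that $X\cap\spn(B)=\emptyset$ for all $B\subseteq S$ with $|B|\le3\gamma m$. It suffices to find an $X$ with $|X|\le2m$ that does not fail. Such an $X$ is nonempty, and its underlying set serves as $I$.

Fix a failing $X$, a set $S$ witnessing this, and the subset $S'$ given by Lemma~\ref{lem:saturate}. Let $Y_0$ retain each member of $Y$ independently with probability $\gamma$. The nonnegative variable $r(Y\cap S')-r(Y_0\cap S')$ has mean at most $\delta$. By the inequalities of Markov and Chebyshev, with probability at least $\frac12$ we have
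\[
r(Y\cap S')-r(Y_0\cap S')\le4\delta,\qquad|Y_0|\le2\gamma m,\qquad|Y\cap S'|\ge pm/4 .
\]
In that case, start from $B=Y_0\cap S'$ and keep adding members of $Y\cap S'$ that lie outside $\spn(B)$. Each step raises $r(B)$ by more than $\tau$, so there are at most $4\delta/\tau=\gamma m$ steps. Hence the following event $\mathcal E$ occurs: For some collection $B$ of at most $3\gamma m$ members of $Y$, the set $\spn(B)$ contains at least $pm/4$ members of $Y$ and none of $X$. We have shown that $\Pr[X\text{ fails}]\le2\Pr[\mathcal E]$.

Now condition on the multiset sum $Z$ of $X$ and $Y$, and suppose that $|Z|\le4m$. Each member of $Z$ goes to $X$ or $Y$ independently with probability $\frac12$. There are at most $(4e/(3\gamma))^{3\gamma m}\le2^{pm/8}$ collections $B$ of at most $3\gamma m$ members of $Z$. Each of them witnesses $\mathcal E$ with probability at most $2^{-pm/4}$. So $\Pr[\mathcal E]\le2^{-pm/8}+\Pr[|Z|>4m]$. Both this bound and $\Pr[|X|>2m]$ are less than $\frac14$ for large $m_0$, and the required $X$ exists.
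\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Take $N=\lceil(20/p)\ln n\rceil$ independent samples of the partition. By the Chernoff bound, we can fix them so that every edge lies inside a part in at least $pN/2$ of the samples. Put $V=V(\X)$ and $\Theta=[N]$. Let $P_\theta(u)$ be the part containing $u$ in sample $\theta$. Properly colour every part of every sample from one palette of at most $d$ colours, and let $c_\theta(u)$ be the colour of $u$ in sample $\theta$.

For $u\in V$ and $B\subseteq\Theta$, define
\[
[u]_B=\bigcap_{\theta\in B}P_\theta(u),\qquad r_u(B)=1-\log_n\big|[u]_B\big|,
\]
where $[u]_\emptyset=V$. Then $r_u$ makes $\Theta$ a ranked set. Let $M$ and $I(u)$ be given by Lemma~\ref{lem:anchors} with parameters $p/2$ and $\eps/2$. The sets $V_I=\{u:I(u)=I\}$ split $V$ into at most $N^M$ classes, and we colour each class separately.

Fix $I$ and put $\ell=n^{\eps/(2|I|)}$. For $v\in V_I$ and $\theta\in I$, let $\mathcal L_\theta(v)$ be the set of parts $P$ of sample $\theta$ such that
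\[
\big|P\cap[v]_B\big|\ge\big|[v]_B\big|/\ell\qquad\text{for some }B\subseteq\Theta\text{ with }|B|\le M .
\]
This list has at most $L=(N+1)^M\ell$ members. It contains $P_\theta(v)$, as we see by taking $B=\{\theta\}$.

We claim that for every edge $uv$ inside $V_I$ there is $\theta\in I$ with $P_\theta(u)\in\mathcal L_\theta(v)$. The set $S$ of samples in which $u$ and $v$ share a part has measure at least $p/2$. Lemma~\ref{lem:anchors} gives $B\subseteq S$ with $|B|\le M$ and $\theta\in I$ such that $|P_\theta(u)\cap[u]_B|\ge|[u]_B|/\ell$. Since $B\subseteq S$, we have $[u]_B=[v]_B$, and the claim follows.

Select each part of each sample $\theta\in I$ independently with probability $1/(2L)$. Say that $v\in V_I$ \emph{survives} if, for every $\theta\in I$, the part $P_\theta(v)$ is selected and no other member of $\mathcal L_\theta(v)$ is. This happens with probability at least $(4L)^{-|I|}$. If adjacent vertices $u$ and $v$ survive, the claim forces $P_\theta(u)=P_\theta(v)$ for some $\theta\in I$, and then $c_\theta(u)\ne c_\theta(v)$. So $(c_\theta)_{\theta\in I}$ properly colours the survivors with at most $d^M$ colours.

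With positive probability, $\lceil2(4L)^{|I|}\ln n\rceil$ independent rounds of selection let every vertex of $V_I$ survive at least once. Since $\ell^{|I|}=n^{\eps/2}$, we obtain
\[
\chi(\X)\le N^M\cdot3\ln n\cdot\big(4(N+1)^M\big)^M\,n^{\eps/2}\,d^M ,
\]
which is at most $n^\eps d^M$ for large $n$.
\end{proof}

\section{Sherali-Adams at small polynomial levels}
\label{sec:upper}

In this section, we prove Theorem~\ref{thm:upper}. A \emph{local independent set of level $k$} in $\X$ is a family of distributions of vectors $(x_u)_{u\in S}\in\{0,1\}^S$, one for each $S\subseteq V=V(\X)$ with $|S|\le k$, that have consistent marginals and are supported on indicator vectors of independent sets. We write $p_u=\Pr[x_u=1]$. Given $W\subseteq V$ and a value $z$ of $(x_w)_{w\in W}$ that has positive probability, conditioning on $z$ gives a local independent set of level $k-|W|$. We denote its vertex probabilities by $p_u(z)$.

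For the next two lemmas, fix $\alpha,\beta\in(0,1)$, let $n$ be large in terms of them, and put $m=\lceil n^\beta\rceil$. Let $\X$ have at most $n$ vertices and a local independent set of level at least $2m+1$ with $p_u\ge\alpha$ for all $u$. Call a set of vertices \emph{predictable} if it is contained in
\[
U_W=\{u:\Var_z\,p_u(z)\ge\alpha^4\}
\]
for some $W$ with $|W|\le m$. Given nonnegative weights on the edges, let $e(U)$ be the total weight of the edges inside $U$, and let $\vol(U)$ be the sum of the weighted degrees of the vertices in $U$.

The following lemma combines conditioning~\cite{BRS} with the propagation of correlation along random walks~\cite{OS,HST}.

\begin{lem}\label{lem:dichotomy}
There is $\lambda=\lambda(\alpha,\beta)\in(0,1)$ such that, for every edge weighting that is not identically zero, some set $U$ with $e(U)\ge\lambda\vol(U)>0$ is predictable or satisfies $\vol(U)\le2m^{-1/4}\vol(V)$.
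\end{lem}

\begin{proof}
Put $q=\alpha^2/4$, and define $\lambda$ by $2\sqrt\lambda=q^{16/\beta}$. Then $\lambda\le\frac14$. Suppose that there is no such set $U$. Let $\pi(U)=\vol(U)/\vol(V)$, and let $Y_0,Y_1,\dots$ be the stationary random walk defined by the weights.

\emph{Conditioning.} For $|W|\le m$, let $\kappa_W(u,v)=\E_z\Cov(x_u,x_v\mid z)$. By the law of total variance, adding $v$ to $W$ lowers $\kappa_W(u,u)$ by at least $\kappa_W(u,v)^2$. As long as $\E_{u,v\sim\pi}\,\kappa_W(u,v)^2>1/m$, we can therefore lower $\E_{u\sim\pi}\,\kappa_W(u,u)\in[0,\frac14]$ by $1/m$ by adding one vertex. So there is $W$ with $|W|\le m$ for which $\kappa=\kappa_W$ satisfies
\begin{equation}\label{eq:global}
\E_{u,v\sim\pi}|\kappa(u,v)|\le m^{-1/2},
\end{equation}
where $u$ and $v$ are independent. Note that $|\kappa|\le\frac14$. Also, $\kappa$ is positive semidefinite on any $m+1$ vertices, being an average of covariance matrices.

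For an edge $uv$, we have $\kappa(u,v)=-\E_z[p_u(z)p_v(z)]\le0$. If the edge is not inside $U_W$, the Cauchy--Schwarz inequality gives
\[
\kappa(u,v)\le-p_up_v+\sqrt{\alpha^4\cdot\tfrac14}\le-\alpha^2/2 .
\]
Since $U_W$ is predictable, our assumption gives $e(U_W)\le\lambda\vol(V)\le e(V)/2$. Hence the numbers $a_j=\E\,\kappa(Y_0,Y_j)$ satisfy $|a_1|\ge q$.

\emph{Correlation survives a long walk.} From $u\sim\pi$, run $m$ independent walks of length $j$, with endpoints $v_1,\dots,v_m$. Positive semidefiniteness gives
\[
\Big(\frac1m\sum_i\kappa(u,v_i)\Big)^2\le\frac14\cdot\frac1{m^2}\sum_{i,i'}\kappa(v_i,v_{i'}).
\]
For $i\ne i'$, the pair $(v_i,v_{i'})$ is distributed as $(Y_0,Y_{2j})$. Taking expectations, we get $a_{2j}\ge4a_j^2-1/m$. Let $t$ be the largest power of two with $q^t\ge m^{-1/8}$. Induction over the powers of two up to $t$ yields
\begin{equation}\label{eq:local}
|a_t|\ge q^t\ge m^{-1/8}.
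\end{equation}
By maximality, $q^{2t}<m^{-1/8}$. So $(2\sqrt\lambda)^t=q^{16t/\beta}\le1/n$.

\emph{A long walk spreads out.} Let $T$ be the transition operator on $L^2(\pi)$, and put $A=m^{1/4}$. By assumption, $\Pr[Y_0,Y_1\in U]\le2\lambda\pi(U)$ whenever $\pi(U)\le2/A$. Let $h\ge0$ be supported on such a set. Integrating over the level sets of $h^2$ gives $\E\min(h(Y_0)^2,h(Y_1)^2)\le2\lambda\|h\|^2$. Therefore
\[
\langle h,Th\rangle\le\sqrt{\E\min(h(Y_0)^2,h(Y_1)^2)\cdot\E\max(h(Y_0)^2,h(Y_1)^2)}\le2\sqrt\lambda\,\|h\|^2 .
\]
As $T$ is self-adjoint with nonnegative entries, $\one_UT\one_U$ has norm at most $2\sqrt\lambda$ whenever $\pi(U)\le2/A$.

Fix $u$ with $\pi(u)>0$. Let $f_j=T^j(\one_{\{u\}}/\pi(u))$ be the density of $Y_j$ given $Y_0=u$, and let $h_j=\max(f_j-A,0)$. The support of $h_j$ has measure at most $1/A$. From $f_j\le A+h_j$ we get $0\le h_{j+1}\le Th_j$. Applying the norm bound to the union of the supports of $h_j$ and $h_{j+1}$ gives $\|h_{j+1}\|\le2\sqrt\lambda\,\|h_j\|$. Hence $\|h_t\|\le\pi(u)^{-1/2}/n$, and
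\[
\E\big[\,|\kappa(u,Y_t)|\ \big|\ Y_0=u\big]\le A\,\E_{v\sim\pi}|\kappa(u,v)|+\pi(u)^{-1/2}/n .
\]
Average over $u\sim\pi$, using~\eqref{eq:global} and $\sum_u\sqrt{\pi(u)}\le\sqrt n$. This gives $|a_t|\le m^{-1/4}+n^{-1/2}$, which contradicts~\eqref{eq:local} for large $n$.
\end{proof}

We now decompose the graph recursively, in the manner of~\cite{ABS,Steurer}.

\begin{lem}\label{lem:partition}
There are $p=p(\alpha,\beta)\in(0,1)$ and a random partition of $V$ into predictable sets and singletons such that each edge lies inside a part with probability at least $p$.
\end{lem}

\begin{proof}
By the minimax theorem, it suffices to find, for each edge weighting of total weight $1$, one such partition that keeps weight at least $p$ inside its parts.

We \emph{refine} a set $P$ as follows. Apply Lemma~\ref{lem:dichotomy} to the weights of the edges inside $P$, and split off the resulting set $U$. We may assume that $U\subseteq P$, as the other vertices have weighted degree zero. Repeat with what is left of $P$. When no weight remains, split the rest into singletons. Each step removes weight at most $\vol(U)$ and keeps $e(U)\ge\lambda\vol(U)$ of it. So the refinement keeps weight at least $\lambda e(P)$ inside its parts. Every new part $U$ is a singleton, is predictable, or has $e(U)\le2m^{-1/4}e(P)$.

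Start from the single part $V$. For $j=\lceil16/\beta\rceil$ rounds, refine all parts that are neither predictable nor singletons. Weight at least $\lambda^j$ is kept. Each part that is still neither predictable nor a singleton contains weight at most $(2m^{-1/4})^j\le2^jn^{-4}$. Splitting these parts into singletons loses at most $2^jn^{-3}$. For large $n$, we can take $p=\lambda^j/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $\alpha\in(0,1)$, consider the following statement.
\begin{quote}
$\mathsf P(\alpha)$: For every $\eps\in(0,1)$ and all large $n$, if $\X$ has at most $n$ vertices and a local independent set of level at least $n^\eps$ with $p_u\ge\alpha$ for all $u$, then $\chi(\X)\le n^\eps$.
\end{quote}
Given a solution of $\SA^k(\X,\K_c)$, the class of a uniformly random colour is a local independent set of level $k$ with $p_u=1/c$ for all $u$. So it suffices to prove $\mathsf P(\alpha)$ for all $\alpha$.

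If $\alpha>\frac12$, then $\X$ has no edges, and $\mathsf P(\alpha)$ holds. For $\alpha\le\frac12$, put $\eta=\alpha^4/4$. We show that $\mathsf P(\alpha+\eta)$ implies $\mathsf P(\alpha)$. This is enough, since the iterates of $\alpha\mapsto\alpha+\alpha^4/4$ eventually exceed $\frac12$.

Given $\eps$, choose the constants in the following order. Put $\beta=\eps/2$, and take $p$ from Lemma~\ref{lem:partition}. Take $M$ from Proposition~\ref{prop:glue} with parameters $p$ and $\eps/2$. Put $\eps'=\eps/(4M)$. For large $n$, the number $m=\lceil n^\beta\rceil$ satisfies $n^\eps\ge2m+1$ and $n^\eps-m\ge n^{\eps'}$.

Let $|W|\le m$. For each value $z$ of positive probability, put $V_z=\{u:p_u(z)\ge\alpha+\eta\}$. Applying $\mathsf P(\alpha+\eta)$ to the conditioned local independent set gives $\chi(\X[V_z])\le n^{\eps'}$.

For $u\in U_W$, the variable $\xi=p_u(z)-p_u$ satisfies $\E\xi=0$, $|\xi|\le1$, and $\E\xi^2\ge4\eta$. Hence $\E\max(\xi,0)=\frac12\E|\xi|\ge2\eta$, and $\Pr_z[u\in V_z]\geq\Pr[\xi\ge\eta]\ge\eta$. So $U_W$ is covered by $\lceil(2/\eta)\ln n\rceil$ of the sets $V_z$. For large $n$, every predictable set therefore induces a graph of chromatic number at most $n^{2\eps'}$.

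Lemma~\ref{lem:partition} and Proposition~\ref{prop:glue} now give $\chi(\X)\le n^{\eps/2}\,n^{2\eps'M}=n^\eps$.
\end{proof}

\section{Constant vs.\ subpolynomial levels}
\label{sec:gap}

Fix $c\ge3$. For $d\geq c$, let $k(n,d)$ be the least level $k$ at which every $n$-vertex graph accepted by $\SA^k(\cdot,\K_c)$ is $d$-colourable. Theorems~\ref{thm:lower} and~\ref{thm:upper} say that
\[
k(n,d)\ge n^{\Omega(1/\log d)}\qquad\text{and}\qquad k(n,\lfloor n^\eps\rfloor)=n^{o(1)}\ \text{ for every fixed }\eps>0 .
\]

\begin{rem}
The first bound is optimal on spectral expanders, up to the constant in the exponent. Suppose that the nontrivial eigenvalues of the random walk on $\X$ have modulus at most $D^{-1/2}$, for large $D$. O'Donnell and Schramm~\cite{OS} proved that $\exp(a\log n/\log D)$ levels then certify that every cut contains at most a $\frac12+2^{-\Omega(a)}$ fraction of the edges. Splitting the colours at random into two nearly equal groups turns a solution of $\SA^k(\X,\K_c)$ into local distributions on cuts of value at least $\frac12+\frac1{2c}$. So $n^{O(1/\log D)}$ levels reject $\X$.
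\end{rem}

In the worst case, the two bounds do not match. The first is not optimal for all constants $c$ and $d$, as~\cite{CNP} shows. The second comes with no explicit rate, because Lemma~\ref{lem:saturate} is proved by compactness. In particular, we do not know whether $k(n,\lfloor n^\eps\rfloor)$ is bounded independently of $n$ for every $\eps>0$. By Theorem~\ref{thm:lower}, such a bound would have to be at least $2^{\Omega(1/\eps)}$.

\end{document}
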